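# Seese's conjecture for stable graph classes and for classes of polynomial clique-width

Claude

*Autonomous unpublished manuscript*

**Abstract.** Seese conjectured in 1991 that every graph class with a decidable monadic second-order theory has bounded clique-width. We prove this for all classes that exclude a half-graph. For arbitrary classes, we prove that decidability forces clique-width $n^{o(1)}$ on $n$-vertex graphs. Both results hold in a strong form: if the bound fails, a first-order transduction already produces sparse graphs of unbounded treewidth. The main tool is a characterization of the classes all of whose transductions have linear neighbourhood complexity.

## 1. Introduction

Poskitt and Plump [1] reduce the correctness of a graph transformation rule to an implication between monadic second-order assertions. They leave automated reasoning about these implications to future work. On which classes of host graphs can such implications be decided?

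If assertions may quantify over edge sets, decidability forces bounded treewidth [2]. The properties verified in [1], such as 2-colourability and acyclicity, need only quantification over vertex sets. We write MSO for this weaker logic, for which the question is a long-standing problem.

**Seese's conjecture** [2]. *Every class of finite graphs with a decidable MSO theory has bounded clique-width.*

### Previous results

- The conjecture holds for planar graphs [2] and for classes of bounded degeneracy [3]. It also holds for line graphs, interval graphs and several other special families [4].
- Courcelle and Oum [5] proved the conclusion under the stronger hypothesis that MSO *with a parity predicate* is decidable.
- Dawar and Sankaran [6] proved undecidability for the then known minimal hereditary classes of unbounded clique-width.
- The sparsification theorem of Dreier, Gajarský and Pilipczuk [9] implies the conjecture for first-order transductions of classes of bounded expansion.

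The conjecture is still listed as open in [7, Section 10]. Gajarský, Pilipczuk and Toruńczyk [8] conjectured more: every class of unbounded clique-width *first-order* transduces a sparse class of unbounded treewidth.

### New results

Let $\lambda(G)$ be the largest $t$ for which $G$ has vertices $a_1,\dots,a_t,b_1,\dots,b_t$ with $a_i$ adjacent to $b_j$ exactly when $i\le j$. This pattern is a *half-graph*. A class is *stable* if $\lambda$ is bounded on it. We write cw, rw and tw for clique-width, rank-width and treewidth.

Call a class *tame* if every graph class of bounded degeneracy that it first-order transduces has bounded treewidth.

**Theorem 1.** *Let $\mathcal C$ be a tame graph class. In particular, $\mathcal C$ may be any class with a decidable MSO theory.*

*(a) There is a function $f$ such that $\mathrm{cw}(G)\le f(\lambda(G))$ for all $G\in\mathcal C$.*

*(b) For every $\delta>0$, all sufficiently large $G\in\mathcal C$ satisfy $\mathrm{cw}(G)\le |V(G)|^{\delta}$.*

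Thus both conjectures hold for all stable classes. They also hold for every class that, for some $\delta>0$, contains arbitrarily large $n$-vertex graphs of clique-width at least $n^\delta$. To my knowledge, (b) is the first nontrivial bound on clique-width derived from MSO decidability alone.

Call a class *meagre* if, whenever it transduces the 1-subdivisions of all graphs in a class $\mathcal K$, the graphs in $\mathcal K$ have bounded average degree. A graph class has *linear neighbourhood complexity* if, for some constant $c$, every nonempty vertex set $X$ in every member has at most $c|X|$ distinct traces $N(v)\cap X$.

**Theorem 2.** *A class is meagre if and only if every graph class that it transduces has linear neighbourhood complexity.*

Dreier, Mählmann, McCarty, Pilipczuk and Toruńczyk [10] proved the bound $|X|^{1+o(1)}$ for the larger family of monadically dependent classes. We use their idea of lowering VC-dimension along the edges of a Hamming graph. The new step is an extremal choice that makes every loss a constant factor. This is essential for Theorem 1(a).

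We do not prove Seese's conjecture in full. Our results show that a counterexample would have to contain arbitrarily large half-graphs, have linear neighbourhood complexity, and have clique-width $n^{o(1)}$.

## 2. Preliminaries

All structures are finite, and undirected graphs are simple.

A *transduction* makes a fixed number of copies of its input and adds a fixed number of arbitrary unary predicates, called colours. It then defines the output universe and relations by first-order formulas. A class $\mathcal C$ *transduces* $\mathcal D$ if one transduction produces every member of $\mathcal D$ from some member of $\mathcal C$. Transductions can be composed, and finitely many can be run on the same input. Hence tameness and meagreness pass to transduced classes, and in particular to subclasses.

**Decidable classes are tame.** Suppose $\mathcal C$ transduces a class of bounded degeneracy and unbounded treewidth. On that class, MSO can simulate edge-set quantification [3]. By the grid minor theorem, an MSO transduction then produces all grids from $\mathcal C$. So the MSO theory of $\mathcal C$ is undecidable [2, 11].

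**Tame classes are meagre.** The 1-subdivisions of graphs of unbounded average degree are 2-degenerate and have unbounded treewidth.

### Matrices

All matrices are over $\mathbb F_2$. We view a matrix as a structure whose elements are its rows and columns. A graph class transduces the class of its adjacency matrices. The *trace* of a row on a column set $X$ is its restriction to $X$.

The *VC-dimension* of a set of rows is the largest size of a column set on which all possible traces occur. The *Hamming graph* of a set of distinct rows joins two rows if they differ in exactly one column. That column is the *direction* of the edge.

**Fact A** [12]. *The Hamming graph of $m$ distinct rows of VC-dimension at most $d$ has at most $dm$ edges.*

The *Littlestone dimension* $\mathrm{Ld}$ of a set of rows is defined recursively. The empty set has dimension $-1$, and a nonempty set has dimension at least $0$. For $r\ge0$, a set has dimension at least $r+1$ if some column splits it into two sets of dimension at least $r$.

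**Fact B** [14, Lemma 6.7.9]. *A class of matrices has bounded Littlestone dimension if and only if its half-graph submatrices have bounded size.*

### Controlling cut-ranks by a sparse graph

For a $V\times V$ matrix $N$ and $X\subseteq V$, put $\bar X=V\setminus X$ and
$$r_X(N)=\max\{\operatorname{rank}N[X,\bar X],\ \operatorname{rank}N[\bar X,X]\}.$$
If $N$ is the adjacency matrix of a graph, this is the *cut-rank* of $X$. The rank-width is the least $k$ for which some subcubic tree with leaf set $V$ has cut-rank at most $k$ at every edge.

Block multiplication gives
$$r_X(N^{T})=r_X(N),\qquad r_X(N+N'),\ r_X(NN')\ \le\ r_X(N)+r_X(N').\tag{1}$$

For a graph $H$ on $V$, let $\nu_H(X)$ be the size of a largest matching between $X$ and $\bar X$. We say that $H$ *$C$-controls* $N$ if $r_X(N)\le C\nu_H(X)$ for all $X$.

If every off-diagonal 1 of $N$ is an edge of $H$, then $H$ 1-controls $N$. This is because a nonsingular submatrix contains a perfect matching of 1s.

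**Lemma 3.** *If $H$ $C$-controls the adjacency matrix of $G$, then $\mathrm{rw}(G)\le C(\mathrm{tw}(H)+1)$.*

*Proof.* Take an optimal tree decomposition of $H$ whose tree is subcubic and in which each vertex $v$ has its own leaf, with a bag containing $v$. Each tree edge defines a cut $X$ of $V$. Every edge of $H$ across this cut has an end that lies in both bags of the tree edge. So $\nu_H(X)\le\mathrm{tw}(H)+1$. ∎

**Lemma 4.** *If $G$ has at most $c|X|$ traces on every nonempty set $X$, then $\mathrm{cw}(G)\le2\max\{1,c\cdot\mathrm{rw}(G)\}$.*

*Proof.* In a cut matrix of rank $r$, each row is determined by its trace on $r$ basis columns. So the matrix has at most $\max\{1,cr\}$ distinct rows. A rooted binary decomposition with at most $w$ distinct rows at every cut gives clique-width at most $2w$ [15]. ∎

## 3. Linear neighbourhood complexity

**Lemma 5.** *Let $\mathcal D$ be a meagre class of sets equipped with two equivalence relations. There is a constant $\alpha\ge1$ such that, if the relations have $p_1$ and $p_2$ classes, their common refinement has at most $\alpha(p_1+p_2)$ classes.*

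*Proof.* Form the bipartite graph whose vertices are the classes of the two relations and whose edges are their nonempty intersections. Colour one representative of each class and one of each nonempty intersection. Using three copies, a transduction produces the 1-subdivision of this graph. So the graph has bounded average degree. ∎

**Proposition 6.** *For every meagre class of matrices there is a constant $c$ such that every nonempty column set $X$ has at most $c|X|$ traces.*

*Proof.* The VC-dimension is bounded by some $d\ge1$. Indeed, if all traces occur on $s$ columns, the traces with two 1s give the 1-subdivision of $K_s$.

Fix a matrix in the class with at least one row and one column. Let $K$ be the maximum, over nonempty column sets $X$, of the number of traces on $X$ divided by $|X|$. Choose a set $A$ attaining the maximum, and put $n=|A|$. We must bound $K$. We will use that
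$$\text{every nonempty column set $X$ has at most $K|X|$ traces.}\tag{2}$$

A *$j$-stage with constant $c$* consists of a column set $A_j\subseteq A$, a row set $B_j$, and a partition of $B_j$ such that:

1. rows in the same part have distinct traces on $A_j$;
2. each part has VC-dimension at most $d-j$ on $A_j$;
3. there are at most $cn$ parts;
4. $|B_j|\ge Kn/c$.

We claim that for each $j\le d$ there are constants $c_j,K_j$ and a transduction, all depending only on the class, such that the transduction produces a $j$-stage with constant $c_j$ whenever $K\ge K_j$.

The claim proves the proposition. In a $d$-stage all parts are singletons, so $Kn/c_d\le c_dn$. Hence $K\le\max\{K_d,c_d^2\}$.

For $j=0$, take $A_0=A$, one row for each trace on $A$, and a single part. Now suppose $j<d$ and we have a $j$-stage with constant $c=c_j$.

*Step 1: finding many Hamming edges.* For $X\subseteq A_j$, let $\varphi(X)$ be the sum, over all parts, of the number of traces of that part on $X$. Apply Lemma 5 to the relations "same part" and "same trace on $X$", treating $X$ as a colour. Together with (2), it gives
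$$\varphi(X)\le\alpha(cn+K|X|),\tag{3}$$
where $\alpha$ depends only on the class and on $j$. For $X=\emptyset$, (3) follows from condition 3.

Choose $X\subseteq A_j$ maximizing
$$\varphi(X)-\frac{K|X|}{2c}.$$
Since $\varphi(A_j)=|B_j|\ge Kn/c$, comparison with $A_j$ gives $\varphi(X)\ge Kn/(2c)$. We may assume $K\ge4\alpha c^2$. Then (3) yields
$$|X|\ge\frac{n}{4\alpha c}.$$

In each part, keep one row for each trace on $X$. Let $\Gamma$ be the disjoint union of the Hamming graphs of the parts on $X$. For $a\in X$, the number of edges of $\Gamma$ with direction $a$ is exactly $\varphi(X)-\varphi(X\setminus\{a\})$. By the choice of $X$, this is at least $K/(2c)$. So the number $m$ of edges of $\Gamma$ satisfies
$$m\ge\frac{Kn}{8\alpha c^2}.$$

*Step 2: choosing directions definably.* By Fact A, at least $m/d$ vertices of $\Gamma$ are not isolated. At most $m/(2d)$ vertices have degree greater than $4d$. So at least $m/(2d)$ have degree between $1$ and $4d$.

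Choose $Y\subseteq X$ uniformly at random. The edges at a vertex have distinct directions. Hence each of these vertices has exactly one edge with direction in $Y$ with probability at least $2^{-4d}$. Fix $Y$ so that the set $B_{j+1}$ of rows with exactly one such edge has size at least $2^{-4d}m/(2d)$.

For $b\in B_{j+1}$, let $a(b)$ be the direction of that edge. The function $a(\cdot)$ is first-order definable once $X$, $Y$ and the kept rows are coloured.

*Step 3: the next stage.* Put $A_{j+1}=X$. Place $b,b'\in B_{j+1}$ in the same new part if they lie in the same old part, $a(b)=a(b')$, and they have the same entry in that column. This structure is produced by a fixed transduction.

Condition 1 is clear, and condition 4 holds with a new constant.

For condition 3, apply Lemma 5 on $B_{j+1}$ to the relations "same old part" and "same direction". There are at most $2\beta(cn+n)$ new parts, where $\beta$ depends only on the class and on $j$.

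For condition 2, suppose that a new part with direction $a$ realizes all traces on $S\subseteq X$. The part is constant on $a$, so $a\notin S$. Each of its rows has a Hamming neighbour in direction $a$ in the old part. Therefore the old part realizes all traces on $S\cup\{a\}$, and $|S|\le d-j-1$. ∎

*Proof of Theorem 2.* Meagreness passes to transduced classes, so Proposition 6 gives one direction. For the other, the 1-subdivision of a graph with $n$ vertices and $m$ edges has at least $m$ traces on its $n$ original vertices. ∎

We also need the following consequence. Its proof is Chazelle's version of Haussler's packing argument [13].

**Lemma 7.** *For every meagre class of matrices there is a constant $k$ with the following property. In every submatrix with distinct rows and at least two columns, some two columns differ in at most $k$ rows.*

*Proof.* Let $c,d\ge1$ be a trace constant and a VC-dimension bound valid for the matrices and their transposes. Suppose the submatrix has $a$ columns and $m\le ca$ rows, and that any two columns differ in at least $\kappa\ge1$ rows. We bound $\kappa$.

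If $a<2c$, then $\kappa\le m<2c^2$. Otherwise put $s=\lfloor a/(2c)\rfloor\ge a/(4c)$. Since $a\le cm$, we have $s\le m$.

Choose $s$ distinct rows at random, and group the columns by their traces on these rows. Give each edge of the Hamming graph on the groups the weight of its smaller group. By Fact A this graph is $2d$-degenerate, so the total weight is at most $2da$.

Now expose all but one of the chosen rows. They define at most $a/2$ groups. The last row splits a group of size $w$ into sizes $w_1,w_2$, with
$$\mathbb E\min(w_1,w_2)\ge\frac{\mathbb E(w_1w_2)}w\ge\frac{(w-1)\kappa}{2m}.$$
So each of the $s$ directions has expected weight at least $a\kappa/(4m)$. Hence $2da\ge sa\kappa/(4m)\ge a\kappa/(16c^2)$, and $\kappa\le32c^2d$. ∎

## 4. Stable classes

Theorem 2 supplies the linear-complexity hypothesis of the sparsification theorem in [9], from which Theorem 1(a) can be deduced. We instead give a short direct proof of the weaker sparsification that we need. The partition by leaders in Lemma 8, and its Ramsey step, follow ideas of [9].

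**Lemma 8.** *Let $\mathcal M$ be a meagre class of matrices of bounded Littlestone dimension. There is a constant $q$ such that the nonzero rows of each $M\in\mathcal M$ have a partition with the following properties.*

- *For each part, some column is 1 on the whole part.*
- *The parts can be $q$-coloured so that no column has 1s in two parts of the same colour.*

*Proof.* Repeatedly apply Lemma 7 and delete one of the two columns it provides. This orders the columns as $a_1,a_2,\dots$ so that each $a_i$ with $i\ge2$ has a *parent* $a_j$, $j<i$, with the following property: among the distinct traces on $\{a_1,\dots,a_i\}$, at most $k$ have different entries at $a_i$ and $a_j$.

Partition the nonzero rows by the first column in which they have a 1. Call that column the *leader* of the part. For a column $a$, let $S(a)$ be the set of parts in which $a$ has a 1. Then $|S(a_1)|\le1$.

If $a_j$ is the parent of $a_i$, then
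$$|S(a_i)\mathbin\triangle S(a_j)|\le k.\tag{4}$$
Indeed, a part in this difference contains a row on which $a_i$ and $a_j$ differ. The trace of that row on $\{a_1,\dots,a_i\}$ is nonzero, and so determines its part.

*Step 1: the set family $\{S(a)\}$ has bounded Littlestone dimension.* Suppose not. By Fact B, for arbitrarily large $N$ there are columns $b_1,\dots,b_N$ and parts $Q_1,\dots,Q_N$ with $Q_i\in S(b_j)$ exactly when $i\le j$. Let $\ell_i$ be the leader of $Q_i$. For $i<j$, choose $x_{ij}\in Q_i$ with $M[x_{ij},b_j]=1$.

By Ramsey's theorem we may assume that the leaders are monotone in the column order. We may also assume that, for $h\notin\{i,j\}$, each of $M[x_{ij},b_h]$ and $M[x_{ij},\ell_h]$ depends only on whether $h<i$, $i<h<j$, or $j<h$.

For each of these two families of columns, the three values must agree. If the first two differ, fix $j=N$ and take $i$ even and $h$ odd. This gives a large half-graph in $M$. If the last two differ, fix $i=1$ and argue in the same way.

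We know that $M[x_{ij},b_h]=0$ for $h<i$. By the definition of leaders, $M[x_{ij},\ell_h]=0$ either for all $h<i$ or for all $h>i$. So all six values are 0.

Keep the rows $x_{ij}$ and the columns $\ell_i,b_j$ with $i\le N/2<j$. In this submatrix, row $x_{ij}$ has 1s exactly at $\ell_i$ and $b_j$. We obtain 1-subdivisions of arbitrarily large complete bipartite graphs, contrary to meagreness.

*Step 2: the sets $S(a)$ have bounded size.* Measure the distance between sets by the size of their symmetric difference. Put $g(0)=0$ and $g(r+1)=2^{r+1}(g(r)+k)+1$.

Consider a sequence of sets that starts at $S$, has steps of length at most $k$, and reaches distance at least $g(r)$ from $S$. We claim that it contains a family of at most $2^r$ sets, all within distance $g(r)+k$ of $S$, of Littlestone dimension at least $r$.

The case $r=0$ is trivial. For $r+1$, stop at the first term $S'$ at distance at least $g(r+1)$ from $S$. Apply the induction hypothesis forwards from $S$ and backwards from $S'$. Since $|S\mathbin\triangle S'|>2^{r+1}(g(r)+k)$, there is an element of $S\mathbin\triangle S'$ on which the first family agrees with $S$ and the second agrees with $S'$. This element separates the two families, which proves the claim.

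Apply the claim along the chain of parents between $a_1$ and $a$. By (4) and Step 1, $|S(a)|\le k'$ for a constant $k'$.

*Step 3: colouring.* Draw an arc from each part to every other part in which its leader has a 1. Out-degrees are at most $k'$, so this digraph has a proper colouring with $2k'+1$ colours. Give rows and leaders the colours of their parts. The leader of a row is now the unique leader of its colour that has a 1 in that row.

Hence the incidence matrix of the family $\{S(a)\}$ is produced by a fixed transduction. By Proposition 6, this family has $O(p)$ traces on any $p$ parts, and each trace has size at most $k'$.

Join two parts if they belong to a common $S(a)$. Any $p$ parts span $O(p)$ edges of this graph, so it has bounded chromatic number. A proper colouring is as required. ∎

A *block matrix* is a matrix together with an equivalence relation on its rows and columns, such that every 1 lies inside an equivalence class. The classes are its *blocks*. To speak of control, we pad a matrix with zeros to a square matrix indexed by all its rows and columns.

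**Proposition 9.** *Let $\mathcal M$ be a meagre class of block matrices whose blocks have Littlestone dimension at most $d$. There are constants $C,D$ and a transduction that produces from each $M\in\mathcal M$ a $D$-degenerate graph that $C$-controls $M$.*

*Proof.* We use induction on $d$. For $d=-1$ there are no rows. Let $d\ge0$.

Each column splits the rows of its block into two sets, and at least one of them has dimension at most $d-1$. Complement the column inside its block if necessary, so that the rows where it is 1 have dimension at most $d-1$. Complementing columns does not change Littlestone dimension. Call the resulting matrix $M'$. These matrices are transduced from $\mathcal M$, and $\mathrm{Ld}(M')\le d$.

In each block, all rows of $M+M'$ are equal. Choose a representative row in each block that has rows, and join it to all other elements of the block. This gives a star forest $F$. We have $M+M'=PQ$, where $P$ sends each row to its representative, and $Q$ records the complemented columns in the representative rows. By (1), $F$ 2-controls $M+M'$.

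Apply Lemma 8 to $M'$. Write $M'=M_1+\dots+M_q$, where $M_i$ keeps the rows of colour $i$. After deleting zero rows and columns, $M_i$ is a block matrix with one block for each part of colour $i$. The blocks are definable, because two rows lie in the same block exactly when they have a 1 in a common column. Each part lies within the 1s of a column of $M'$, so each block has dimension at most $d-1$.

The matrices $M_i$ form a class transduced from $\mathcal M$. By induction, a transduction produces graphs $H_i$ of bounded degeneracy that control them with a bounded constant. By (1), the graph $F\cup H_1\cup\dots\cup H_q$ is as required. ∎

*Proof of Theorem 1(a).* Fix $t$ and consider the graphs $G\in\mathcal C$ with $\lambda(G)\le t$. Their adjacency matrices form a meagre class, which has bounded Littlestone dimension by Fact B.

Apply Proposition 9 with a single block. It gives a graph $H$ on two copies of $V(G)$. Identify the two copies of each vertex to obtain a graph $H'$ on $V(G)$, still of bounded degeneracy.

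By König's theorem, the edges of $H'$ across a cut $X$ are covered by $\nu_{H'}(X)$ vertices. The copies of these vertices cover the corresponding cut of $H$. Hence $H'$ $2C$-controls the adjacency matrix of $G$.

The graphs $H'$ are transduced from $\mathcal C$, so by tameness they have bounded treewidth. Lemmas 3 and 4 now bound $\mathrm{cw}(G)$ in terms of $t$ and $\mathcal C$. ∎

## 5. Arbitrary classes

Without stability, we first find a controlling graph of out-degree $n^{\varepsilon}$. We then use random sampling to pass to bounded degeneracy. Treewidth, minors and control for a digraph refer to its underlying graph.

**Lemma 10.** *Let $\mathcal C$ have linear neighbourhood complexity, and let $h\ge1$ be an integer. There is a transduction that produces, from each $G\in\mathcal C$ with $n\ge2^h$ vertices, a digraph $D$ on $V(G)$ that has out-degree $O(n^{1/h}\log n)$ and $(5h+1)$-controls the adjacency matrix $M$ of $G$.*

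*Proof.* Let $c\ge1$ be the trace constant, and put $R=cn^{1/h}$. We construct sets $V(G)=V_0\supseteq V_1\supseteq\dots\supseteq V_h$.

Given $V_i$, sample $\lceil|V_i|/R\rceil$ of its vertices independently and uniformly. Suppose the neighbourhoods of two vertices differ on more than $2R\ln n$ vertices of $V_i$. Then the sample fails to distinguish them with probability at most $n^{-2}$. So we can fix a sample $S_i$ that distinguishes all such pairs.

Let $V_{i+1}\subseteq V_i$ contain one representative for each trace of $V_i$ on $S_i$. Let $p_i:V_i\to V_{i+1}$ send each vertex to its representative. Then $|V_{i+1}|\le|V_i|n^{-1/h}+c$, and so $|V_h|\le2c+1$.

Define three $V(G)\times V(G)$ matrices, each zero outside $V_i\times V_i$:

- $M_i$ agrees with $M$ on $V_i\times V_i$;
- $P_i[x,y]=1$ exactly when $y=p_i(x)$;
- $E_i[x,y]=M[x,y]+M[p_i(x),y]$.

Since $M$ is symmetric, comparing entries gives
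$$M_i=P_iM_{i+1}P_i^{T}+E_i+P_iE_i^{T}.\tag{5}$$

Let the arcs of $D$ be the off-diagonal 1s of $M_h$ and of all $P_i,E_i$ with $i<h$. This digraph is definable from the colours $V_i,S_i$. A vertex in $V_i\setminus V_{i+1}$ has out-arcs only from $P_i$ and $E_i$, so its out-degree is at most $1+2R\ln n$. A vertex in $V_h$ has out-degree at most $2c$.

By (1) and (5), $r_X(M_i)\le r_X(M_{i+1})+5\nu_D(X)$. Also $r_X(M_h)\le\nu_D(X)$. Summing these inequalities proves the lemma. ∎

**Lemma 11.** *There is a single transduction with the following property. Let $D$ be an $n$-vertex digraph of out-degree at most $\Delta$ with a $k\times k$ grid minor. Let $t\ge2$ and $q\ge1$ be integers with*
$$\left(\frac{2t^2(\Delta+1)}k\right)^{q}<\frac1n .$$
*Then the transduction produces from $D$ an $8q$-degenerate graph $J$ with $\mathrm{tw}(J)+1\ge t/(8q)$.*

*Proof.* Let $B_{ij}$ be the branch sets of the minor, and let $\Gamma$ be the $t\times t$ grid. For each $u\in V(\Gamma)$, independently choose a uniform pair $(i_u,j_u)\in[k]^2$. Let $T_u$ be the union of the branch sets in row $i_u$ or column $j_u$.

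Write $N^+[v]$ for $v$ together with its out-neighbours. The set $T_u$ meets $N^+[v]$ with probability at most $2(\Delta+1)/k$. So the probability that $N^+[v]$ meets $T_u$ for at least $q$ vertices $u$ is less than $1/n$. Fix an outcome in which this happens for no $v$, and choose $w_u\in B_{i_uj_u}$ for each $u$.

Call two vertices *close* if both lie in some $N^+[v]$. Adjacent vertices are close. For each edge $uu'$ of $\Gamma$, the set $T_u\cup T_{u'}$ is connected. Inside this set, choose a shortest sequence from $w_u$ to $w_{u'}$ in which consecutive terms are close.

Each $N^+[v]$ contains at most two terms of one sequence, since three would allow a shortcut. It meets fewer than $4q$ sequences, because $\Gamma$ has maximum degree at most 4.

Let $X$ be the set of all terms of all the sequences. Let $J$ be the bipartite graph between $X$ and a separate copy of $V(D)$, in which the copy of $v$ is adjacent to $N^+[v]\cap X$. This is a fixed transduction of $D$. Every vertex on the second side has degree at most $8q$, so $J$ is $8q$-degenerate.

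Each sequence extends to a walk in $J$, by inserting a witness of closeness between consecutive terms. Every vertex of $J$ lies on fewer than $4q$ of these walks. For vertices $x\in X$ this uses $x\in N^+[x]$.

For $u\in V(\Gamma)$, let $Q_u$ be the union of the walks for the edges at $u$. Each $Q_u$ is connected, and $Q_u$ meets $Q_{u'}$ whenever $uu'$ is an edge. Every vertex of $J$ lies in at most $8q$ of the sets $Q_u$.

In a tree decomposition of $J$, replace each bag by the set of those $u$ for which $Q_u$ meets the bag. This gives a tree decomposition of $\Gamma$. Hence $t\le\mathrm{tw}(\Gamma)+1\le8q(\mathrm{tw}(J)+1)$. ∎

*Proof of Theorem 1(b).* By Theorem 2, $\mathcal C$ has linear neighbourhood complexity. By Lemma 4, it suffices to prove the statement for rank-width. Suppose that, for some $\delta>0$, the class contains arbitrarily large $n$-vertex graphs $G$ with $\mathrm{rw}(G)\ge n^\delta$.

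Fix an integer $h>33/\delta$, and let $D$ be given by Lemma 10. For large $n$, its maximum out-degree $\Delta$ satisfies $2(\Delta+1)\le n^{\delta/33}$. By Lemma 3,
$$\mathrm{tw}(D)\ge\frac{n^\delta}{5h+1}-1.$$

The polynomial grid minor theorem [16, 17] implies that, for large $k$, treewidth at least $k^{10}$ forces a $k\times k$ grid minor. So for large $n$, the digraph $D$ has such a minor with $k=\lceil n^{\delta/11}\rceil$.

Put $t=\lfloor n^{\delta/66}\rfloor$ and $q=h$. Then $2t^2(\Delta+1)/k\le n^{-\delta/33}$, so Lemma 11 applies. Composing the two transductions, we obtain $8h$-degenerate graphs of treewidth $\Omega(n^{\delta/66})$. This contradicts tameness. ∎

## 6. Consequence for graph programs

Regard a simple graph as a symmetric directed graph. Call an assertion of [1] *node-monadic* if it has no edge-set quantifier. On simple graphs, such assertions and MSO sentences translate effectively into each other. This follows from the translations in [1, Appendix A], since an edge is determined by its ends and the path predicate needs only vertex sets.

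The *verification problem over $\mathcal C$* is as follows. Given node-monadic assertions $c,d$ and a rule $r$ with node-monadic application conditions, decide whether $\{c\}\,r\,\{d\}$ holds on all inputs from $\mathcal C$.

**Corollary 12.** *If the verification problem over $\mathcal C$ is decidable, then both bounds of Theorem 1 hold. If $\mathcal C$ is stable and is defined by an MSO sentence, the problem is decidable if and only if $\mathcal C$ has bounded clique-width.*

*Proof.* For the empty rule $r$, the triple $\{\mathtt{true}\}\,r\,\{d\}$ holds exactly when $d$ is true throughout $\mathcal C$. So a decision procedure for verification decides the MSO theory of $\mathcal C$, and Theorem 1 applies.

Conversely, the weakest liberal precondition construction of [1] introduces no edge-set quantifiers. It therefore reduces verification to the MSO theory of $\mathcal C$. That theory is decidable when $\mathcal C$ is MSO-definable and has bounded clique-width [11]. ∎
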